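# Twistor spaces and the global Torelli theorem for singular symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regular locus of a compact Kähler symplectic variety carries a hyperkähler metric in every Kähler class. We prove that the twistor space of this metric extends over the singular set, as a normal complex space that is a locally trivial family over $\mathbb P^1$. We deduce the global Torelli theorem and the surjectivity of the period map for all primitive symplectic varieties, with no hypothesis on $b_2$ or on the singularities.

## 1. Introduction

A *symplectic variety* is a connected normal complex space $X$ whose regular locus carries a closed nondegenerate holomorphic 2-form that extends to a resolution [Be]. It is *primitive* if it is compact and Kähler, $H^1(X,\mathcal O_X)=0$, and this form spans the holomorphic 2-forms on $X_{\rm reg}$. In that case $H^2(X,\mathbb Z)/\text{torsion}$ carries the Beauville–Bogomolov–Fujiki form $q$, of signature $(3,b_2-3)$.

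Fix a lattice $\Lambda$. Gluing locally trivial Kuranishi families gives the moduli space $\mathfrak M_\Lambda$ of $\Lambda$-marked primitive symplectic varieties. It has a period map
$$\mathcal P:\mathfrak M_\Lambda\to\mathcal D=\{[v]\in\mathbb P(\Lambda_{\mathbb C}): q(v)=0,\ q(v,\bar v)>0\}.$$

**Previous results.** For manifolds, Huybrechts [Hu1] proved that $\mathcal P$ is surjective on each component, and Verbitsky [Ve] proved the global Torelli theorem. Both proofs rest on twistor families.

For singular varieties, local Torelli theorems were proved by Namikawa [Na] and Kirschner [Ki], and in general by Bakker and Lehn [BL2]. The global theorem is known for varieties with a crepant resolution [BL1] and for a class of orbifolds [Me]. In those two cases classical twistor theory is available.

The best general result is [BL2, Theorem 1.1], which replaces twistor families by Ratner's theorem. It assumes $b_2\ge5$. It identifies the Hausdorff reduction of a component of $\mathfrak M_\Lambda$ with the complement of a countable subset of $\mathcal D$, and it gives surjectivity for $\mathbb Q$-factorial terminal singularities.

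Symplectic singularities are now known to be hyperkähler cones [XZ, Od]. To my knowledge, however, twistor families have not been constructed for general compact symplectic varieties.

**Theorem A.** *Let $X$ be a compact Kähler symplectic variety with regular locus $M$. Let $g$ be the Ricci-flat metric on $M$ of a Kähler class of $X$. Let $(I_\lambda)_{\lambda\in S^2=\mathbb P^1}$ be a hyperkähler structure for $g$ containing the given complex structure. Then the twistor complex structure on $M\times\mathbb P^1$ extends to a structure of normal complex space on the topological space $Z=X\times\mathbb P^1$, with the following properties.*

1. *The projection $Z\to\mathbb P^1$ is a locally trivial deformation of $X$; that is, it is a product locally on $Z$.*
2. *Every fibre $X_\lambda$ is a compact Kähler symplectic variety whose regular locus is exactly $(M,I_\lambda)$. It is primitive if $X$ is.*
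3. *The metric $g$ is the Ricci-flat metric of a Kähler class on $X_\lambda$.*

**Theorem B.** *Let $\mathfrak M$ be any connected component of $\mathfrak M_\Lambda$. Then $\mathcal P:\mathfrak M\to\mathcal D$ is surjective. Two points of $\mathfrak M$ have the same period if and only if they are inseparable, and then the two varieties are bimeromorphic. A very general period has exactly one preimage.*

So the Hausdorff reduction of $\mathfrak M$ is all of $\mathcal D$. In particular, two primitive symplectic varieties are bimeromorphic whenever some parallel transport operator of locally trivial families between them is a Hodge isometry.

**Method.** The difficulty is to find any $I_\lambda$-holomorphic function near a singular point. There is no polarization, and no neighbourhood is known to be pseudoconvex for $I_\lambda$. We first construct approximate Kähler potentials at every point and scale, adapting the peak sections of Donaldson and Sun [DS]. The main new step, in §5, repeatedly improves these potentials and reglues them by taking maxima, in the manner of Richberg, at infinitely many scales. The limit is an exactly plurisubharmonic function on the twistor space, and Hörmander's method then applies.

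The proof uses one recent preprint, the theorem of Guo, Song and Sturm stated as (I3) below.

## 2. The metric space and its blow-ups

### 2.1 Results used

Let $\dim X=N=2n$. Symplectic singularities are rational and Gorenstein [Be]. Holomorphic forms on the regular locus of a space with rational singularities extend to resolutions [KS]. We use three theorems about compact Kähler symplectic varieties.

* **(I1)** [EGZ, Pă] Each Kähler class contains a unique closed positive current with bounded local potentials whose Monge–Ampère measure is a constant multiple of the canonical measure. On $M$ it is a smooth Ricci-flat Kähler metric $g$.
* **(I2)** [CGGN] Holomorphic tensors on $M$ are parallel for $g$. In particular $g$ is hyperkähler.
* **(I3)** [GSS, Theorem 1.1, Corollaries 1.1 and 1.2] The metric completion of $(M,g)$ is homeomorphic to $X$ and is a noncollapsed $\mathrm{RCD}(0,4n)$ space. Its metrically regular set is $M$, and $\dim_{\mathcal H}(X\setminus M)\le4n-4$.

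Write $I_\lambda=\sum\lambda_aI_a$, with $I_1$ the given complex structure. Put $\omega_\lambda=g(I_\lambda\cdot,\cdot)$ and $\sigma=\omega_2+i\omega_3$.

The map $H^2(X,\mathbb R)\to H^2(M,\mathbb R)$ is injective. Indeed, $H^2(X)$ injects into the cohomology of a resolution, and its image meets the span of the exceptional divisors trivially by the negativity lemma. The class of $\sigma$ comes from $H^2(X,\mathbb C)$ [Ki, §3.1 and Appendix B.2], and so does the class of $\omega_1$. Since $X$ is compact and locally contractible,
$$\omega_\lambda\text{ is exact on }B(x,r)\cap M\text{ for all }x,\lambda\text{ and all }r\text{ below a fixed radius.}\tag{2.1}$$

We use the following standard facts on noncollapsed RCD spaces without further comment:

* the Poincaré, Sobolev and mean value inequalities, and the Sobolev-to-Lipschitz property;
* the interior gradient estimate for $\Delta u=\text{const}$ [Ji];
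* compactness, volume convergence, volume rigidity, conical tangent cones and the stratification [DG];
* the description of almost splitting by harmonic splitting maps, and the fact that limits of spaces without boundary have no boundary [BNS].

**Notation.** We write $U^\circ$ for the regular part of an open set $U$. Forms are defined on $U^\circ$, but $L^p_{\rm loc}(U)$ means integrability up to the singular set. The symbol $\|\gamma\|_{z,r}$ denotes the square root of the mean of $|\gamma|^2$ over $B(z,r)$. Equations $\Delta u=\text{const}$ are meant weakly, for $u\in W^{1,2}_{\rm loc}(U)$. We put $d^c=i(\bar\partial-\partial)$, so that $|z|^2/4$ is a potential for the flat metric.

Suppose the singular set is closed and of codimension at least 4. Covering it by small balls gives, on any bounded region and for any $p<4$, Lipschitz functions $0\le\chi_j\le1$ that vanish near the singular set and satisfy
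$$\chi_j\to1\ \text{a.e.},\qquad\|\nabla\chi_j\|_{L^p}\to0.\tag{2.2}$$
In particular $C_c^\infty(U^\circ)$ is dense in $W^{1,2}_0(U)$. Hence $W^{1,2}$ solutions and subsolutions on $U^\circ$ are weak solutions and subsolutions on $U$.

### 2.2 Blow-ups

Density gaps for singular Kähler–Einstein metrics appear in [Sz, GSS]. The hyperkähler case has a short direct proof.

**Lemma 2.1.** *There is $\varepsilon>0$ such that every point of $X$ of volume density greater than $1-\varepsilon$ lies in $M$.*

*Proof.* On a small ball about such a point $x$ there is a harmonic map $u$ to $\mathbb R^{4n}$ with $|\nabla u|\le C$ and the following properties. The mean of the Gram matrix $G=(\langle du^i,du^j\rangle)$ is close to the identity, and $E(r)=r\|\operatorname{Hess}u\|_{x,r}$ is small.

Suppose that $E(r)$ is small and that the mean of $G$ on $B(x,r)$ is within $1/4$ of the identity. We claim that
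$$E(sr)\le CsE(r)+C_sE(r)^2\qquad(0<s<1/8).\tag{2.3}$$
Scale so that $r=1$, and write $E=E(1)$ and $I_0=\mathrm{Id}$. The forms $I_adu^i$ satisfy $\nabla^*\nabla(I_adu^i)=0$. So the functions $f=\langle I_adu^i,du^j\rangle$ satisfy
$$|\nabla f|\le C|\operatorname{Hess}u|,\qquad|\Delta f|\le C|\operatorname{Hess}u|^2.$$
Let $h$ be the harmonic replacement of $f$ on $B(x,1)$. Then $\|\nabla h\|_{L^2}\le CE$. Testing against bounded solutions of the Dirichlet problem gives $\|f-h\|_{L^1}\le CE^2$. By the gradient estimate, the mean of $|f-h(x)|$ on $B(x,4s)$ is at most $CsE+C_sE^2$.

Let $A_a$ be the matrix of the values $h(x)$, and put
$$\alpha=I_adu^i-\sum_j(A_aA_0^{-1})_{ij}\,du^j.$$
The means of $|\langle\alpha,du^k\rangle|$ on $B(x,4s)$ obey the same bound. By the Poincaré inequality, $G\ge1/2$ outside a set of measure $CE^2$. Since $\alpha$ is bounded, the mean of $|\alpha|$ obeys this bound too. As $\nabla^*\nabla\alpha=0$, the mean value and Caccioppoli inequalities give
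$$s\|\nabla\alpha\|_{x,s}\le CsE+C_sE^2.$$
For $a=1,2,3$, the form $d\alpha=d(I_adu^i)$ determines the $I_a$-invariant part of $\operatorname{Hess}u^i$. These three parts determine the Hessian, because a symmetric form that is anti-invariant under $I_1$ and $I_2$ is invariant under $I_3$. This proves (2.3).

Fix $s$ with $Cs\le1/4$. The means of $G$ on successive balls differ by at most $C_sE$. So for small $\varepsilon$ we can iterate indefinitely. Then $E(s^kr)\to0$ geometrically, and the means of $G$ converge to an invertible matrix. Hence $\mathbb R^{4n}$ is a tangent cone at $x$, and $x\in M$ by (I3). ∎

A *blow-up* is a pointed Gromov–Hausdorff limit of $(X,r_i^{-2}g,x_i)$ with $r_i\to0$. The points $x_i$ may vary. Tangent cones of blow-ups are again blow-ups.

**Lemma 2.2.** *The regular set $Y^\circ$ of a blow-up $Y$ is open. Along a subsequence, the hyperkähler structures converge smoothly on $Y^\circ$. The set $Y\setminus Y^\circ$ has Hausdorff codimension at least 4.*

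*Proof.* If a ball in $X$ has almost Euclidean volume, then the concentric half ball lies in $M$, by volume rigidity and Lemma 2.1. Anderson's theorem [An] then bounds the curvature on a smaller ball. With volume convergence, this gives the first two assertions.

The space $Y$ has no boundary, and the holonomy of the regular part of each of its tangent cones lies in $\mathrm{Sp}(n)$. The fixed space of an element of $\mathrm{Sp}(n)$ has dimension divisible by 4. This excludes singular cones $\mathbb R^{4n-2}\times C(S^1)$. In a cone $\mathbb R^{4n-3}\times C(\Sigma)$, the surface $\Sigma$ is therefore smooth of curvature 1, and the same fact excludes $\Sigma=\mathbb{RP}^2$. So all singular points lie in the $(4n-4)$-dimensional stratum. ∎

### 2.3 The twistor structure

The manifold $Z^\circ=M\times\mathbb P^1$ has the integrable complex structure $\mathcal I=I_\lambda\oplus i$ [HKLR]. We work over the unit disc $\mathbb D$ of an affine coordinate $\zeta$. After rotating $(I_1,I_2,I_3)$, any point of $\mathbb P^1$ can be the centre of this disc. The symplectic form of the fibre over $\zeta$ is
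$$\sigma_\zeta=\sigma+2\zeta\omega_1-\zeta^2\bar\sigma.$$

Give $X\times\mathbb D$ the product metric. Its Hermitian form is $\Omega=\omega_\zeta+\frac i2d\zeta\wedge d\bar\zeta$. Put $m=N+1$, and let $\operatorname{tr}$ denote contraction with $\Omega$, so that $\operatorname{tr}\Omega=m$. We need three facts.

* The tensors $\nabla\mathcal I$ and $d\Omega$ are bounded.
* The form $d\zeta\wedge\sigma_\zeta^n$ is a holomorphic volume form whose norm depends only on $\zeta$.
* We have $d\Omega^{m-1}=0$, because $\omega_\zeta^N$ is independent of $\zeta$.

The last fact gives, as in the Kähler case,
$$\operatorname{tr}dd^cf=\Delta f=-2\bar\partial^*\bar\partial f,\qquad|\bar\partial^*\gamma^{0,1}|\le|d^*\gamma|+|\operatorname{tr}d\gamma|\tag{2.4}$$
for functions $f$ and real 1-forms $\gamma$.

## 3. $L^2$ theory across the singular set

In this section $U$ is an open subset of one of the following spaces, whose metric may be scaled up.

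* *Kähler case.* The space is $X$, a blow-up $Y$, or $Y\times\mathbb C$, with a parallel complex structure given by some $I_\lambda$, and Kähler form $\Omega$. We fix a Hermitian line bundle $L$ on $U^\circ$ whose curvature satisfies $iF=k\Omega$ for a constant $k$.
* *Twistor case.* The space is $(X\times\mathbb D,\mathcal I,\Omega)$. Here $L$ is trivial and $k=0$.

Let $D=\sqrt2(\bar\partial+\bar\partial^*)$ act on $L$-valued $(0,*)$-forms, in the sense of distributions on $U^\circ$. A *test form* is a smooth form with compact support in $U^\circ$.

**Lemma 3.1.** *Suppose $\psi,D\psi\in L^2_{\rm loc}(U)$, and let $\eta$ be Lipschitz with compact support in $U$. Then $\eta\psi$ is a $W^{1,2}$-limit of test forms, and*
$$\|\nabla(\eta\psi)\|\le C(n,k)\big(\|D(\eta\psi)\|+\|\eta\psi\|\big).$$

*Proof.* The operator $D$ differs from a spin$^c$ Dirac operator by an endomorphism that is linear in $d\Omega$ [Bis], and hence bounded. So we may assume that $D$ is that Dirac operator. By the Lichnerowicz formula, $D^2-\nabla^*\nabla$ is bounded. This proves the estimate for test forms.

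Shrink $U$ so that $\psi,D\psi\in L^2(U)$. By von Neumann's formula for the adjoint of a symmetric operator, $\psi$ is the sum of a graph limit of test forms and two $L^2$ solutions of $D\psi=\pm i\psi$. It suffices to show that such a solution is locally bounded on $U$, since then $\chi_j\eta\psi\to\eta\psi$ in the graph norm.

Let $\nu$ be the real dimension. The Dirac equation bounds $|\nabla_1\psi|$ by $|\psi|+\sum_{j>1}|\nabla_j\psi|$ in any orthonormal frame. Taking the first vector along $\nabla|\psi|$ gives the refined Kato inequality
$$|\nabla\psi|^2\ge(1+1/\nu)\,|\nabla|\psi||^2-|\psi|^2.$$
Together with the Lichnerowicz formula, this shows that $v=\max(|\psi|^{1-1/\nu},1)$ satisfies $\Delta v\ge-Cv$ on $U^\circ$. Moreover $v\in L^p$ with $p=2\nu/(\nu-1)>2$.

Fix $1<s<p/2$, and test the inequality against $\chi_j^2\eta^2v^{s-1}\min(v,T)^\beta$, where $\beta\ge0$. The terms containing $\nabla\chi_j$ are controlled by $\int\eta^2v^s|\nabla\chi_j|^2$. This tends to zero by Hölder's inequality and (2.2), because $p/s>2$. So Moser's iteration proceeds as if there were no singular set, and $v$ is locally bounded. ∎

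In particular, a holomorphic function on $U^\circ$ that lies in $L^2_{\rm loc}(U)$ is harmonic on $U$, and hence locally Lipschitz.

**Lemma 3.2.** *Let $k\ge0$. Let $\rho$ be Lipschitz, smooth on the regular part, with $dd^c\rho\ge\Omega/2$. Suppose $U=\{\rho<0\}$ is relatively compact in the domain of $\rho$, and let $U'\Subset U$. For each $\bar\partial$-closed $L$-valued $(0,1)$-form $\beta\in L^2(U)$ there is $f$ with*
$$\bar\partial f=\beta,\qquad\|f\|_{L^2(U')}\le C(1+k)^{-1/2}\|\beta\|_{L^2(U)}.$$
*The constant $C$ does not depend on $L$ or $k$.*

*Proof.* Use the weight $e^{-w}$ with $w=-A/\rho$ and $A$ large. Then $dd^cw\ge A\Omega/(2\rho^2)$. Put $Q(u)=\|\bar\partial u\|_w^2+\|\bar\partial^*_wu\|_w^2$. The torsion and the curvature of the canonical bundle are bounded. So the Bochner–Kodaira–Nakano inequality [De, Ch. VII] gives, for test $(0,1)$-forms,
$$c\int(k+A\rho^{-2})|u|^2e^{-w}\le Q(u),\tag{3.1}$$
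with $c>0$ independent of $A$ and $k$.

Now suppose only that $\|u\|_w$ and $Q(u)$ are finite. Let $\eta=\min(1,|\rho|/\delta)$. By Lemma 3.1, inequality (3.1) applies to $(\eta-\varepsilon)_+u$. Letting $\varepsilon\to0$ gives
$$c\int(k+A\rho^{-2})\eta^2|u|^2e^{-w}\le2Q(u)+C\delta^{-2}\int_{|\rho|<\delta}|u|^2e^{-w},$$
where $C$ depends only on the Lipschitz constant of $\rho$. On $\{|\rho|<\delta\}$ we have $\eta^2\rho^{-2}=\delta^{-2}$. So the last term is absorbed on the left once $cA\ge C$. Letting $\delta\to0$ gives $(1+k)\|u\|^2_w\le C'Q(u)$. The usual Hahn–Banach argument now produces $f$. ∎

## 4. Approximate potentials at every scale

The first lemma is the argument of [DS].

**Lemma 4.1.** *For each $\varepsilon>0$ there are $\ell_0$ and $R$ such that the following holds for all small $r$, all $x$ and all $\lambda$. Let $L$ be a Hermitian line bundle on $B(x,\sqrt r)^\circ$ with $iF=r^{-2}\omega_\lambda$. Then for some $\ell\le\ell_0$, with $t=r/\sqrt\ell$, there is a test section $s_0$ of $L^\ell$ which, in the metric $t^{-2}g$, is supported in $B(x,R)$ and satisfies*
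$$\|\bar\partial s_0\|_{L^2}\le\varepsilon,\qquad\big\||s_0|-e^{-\operatorname{dist}(x,\cdot)^2/4}\big\|_{L^2(B(x,3))}\le\varepsilon.$$

*Proof.* Take any sequence $(x_i,\lambda_i,r_i,L_i)$ with $r_i\to0$. It suffices to find $\ell$ and $R$ that work for infinitely many $i$.

Pass to a blow-up $(Y,y)$. Flat unitary line bundles on a compact domain form a compact group, so a subsequence of the $L_i$ converges on $Y^\circ$, modulo gauge, to a bundle $L_Y$. Take a tangent cone $K$ at $y$ along scales $\ell_j^{-1/2}$, with $\ell_j$ integers. Along a subsequence, $L_Y^{\ell_j}$ converges to a bundle $L_K$ on $K^\circ$.

Let $\varrho$ be the radius on $K$. The Kähler form of $K$ is $dd^c(\varrho^2/4)$. So $L_K$ is the tensor product of a flat bundle $\chi$ with the trivial holomorphic bundle $L_0$ in which $|1|=e^{-\varrho^2/4}$. A dilation identifies $(K,a\,g_K,L_K^a)$ with $(K,g_K,L_0\otimes\chi^a)$. By compactness, suitable powers $\chi^a$ converge to the trivial bundle.

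Cut off the section $1$ of $L_0$ at a large radius and, using (2.2), near the singular set. This gives a test section satisfying both estimates with $\varepsilon/2$. Choose $a$, then $j$, then $i$, and transplant this section, taking $\ell=a\ell_j$. ∎

**Lemma 4.2.** *Let $k=1$ in the Kähler case. If $s,\bar\partial s\in L^2(B(x,3))$ and $\bar\partial^*\bar\partial s=0$, then $|s|+|\nabla s|\le C\|s\|_{L^2(B(x,3))}$ on $B(x,2)$.*

*Proof.* By Lemma 3.1, $s\in W^{1,2}_{\rm loc}$. Both $\nabla^*\nabla s$ and $\partial^*\partial s$ are constant multiples of $s$. So Lemma 3.1 also applies to $\bar\partial s$ and to the $L^{-1}$-valued form $\overline{\partial s}$. Hence $\nabla s\in W^{1,2}_{\rm loc}$. The metric is Ricci-flat and the curvature of $L$ is parallel, so by Bochner's formula both $|s|$ and $|\nabla s|$ satisfy $\Delta v\ge-Cv$. The Caccioppoli and mean value inequalities finish the proof. ∎

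**Proposition 4.3.** *There are constants $\theta\in(0,1)$ and $C$, and an increasing function $e(r)$ tending to $0$ as $r\to0$, with the following property. For all $x$, all $\lambda$ and all small $r$, there are $t\in[\theta r,r]$ and a function $p$ on $B(x,t)$ such that*
$$\Delta p=N,\qquad p(x)=0,\qquad|\nabla p|\le Ct,\qquad|p-\operatorname{dist}(x,\cdot)^2/4|\le t^2/100,$$
*and $dd^c_\lambda p=\omega_\lambda+d\gamma$ for a smooth 1-form $\gamma$ with $\|\gamma\|_{x,t}\le e(r)\,t$.*

It is essential for §5 that $\theta$ stays fixed while $e(r)\to0$.

*Proof.* By (2.1) there is a bundle $L$ as in Lemma 4.1. Apply that lemma with a small fixed $\varepsilon$, and put $\theta=\ell_0^{-1/2}$. Work in the metric $t^{-2}g$ on $B(x,R')$, where $R'=r^{-1/2}$.

For test $(0,1)$-forms with values in $L^\ell$, the Bochner–Kodaira formula gives
$$\|u\|^2\le\|\bar\partial u\|^2+\|\bar\partial^*u\|^2.\tag{4.1}$$
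So there is $\xi\in W^{1,2}_0$ with $(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)\xi=\bar\partial s_0$ and $\|\bar\partial\xi\|^2+\|\bar\partial^*\xi\|^2\le\varepsilon^2$. Put $s=s_0-\bar\partial^*\xi$.

Lemma 3.1, applied to $D\xi$, bounds $\bar\partial s$ in $L^2(B(x,R'-1))$ by $C\varepsilon$. Also $\bar\partial s=\bar\partial^*\bar\partial\xi$, so $D\bar\partial s=0$. By Lemma 3.1 again, we may apply (4.1) to $\eta\bar\partial s$, where $\eta$ is a cutoff with $|\nabla\eta|\le C/R'$. This gives
$$\|\bar\partial s\|_{L^2(B(x,3))}\le C/R'.$$

By Lemma 4.2, $|s|$ is uniformly Lipschitz on $B(x,2)$. It is also within $2\varepsilon$ of the Gaussian in $L^2$. So if $\varepsilon$ is small, $p_0=-\log|s|$ is uniformly Lipschitz and within $1/400$ of $\operatorname{dist}^2/4$ on $B(x,2)$.

Write $\nabla s/s=-dp_0-i\alpha$ with $\alpha$ real. Then $d\alpha=\omega_\lambda$. The form $\gamma_0=d^cp_0-\alpha$ satisfies $|\gamma_0|\le C|\bar\partial s|$, and $dd^cp_0=\omega_\lambda+d\gamma_0$.

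Finally, solve $\Delta p=N$ with $p-p_0\in W^{1,2}_0(B(x,2))$. Since $\Delta p_0-N=\pm d^*(I_\lambda\gamma_0)$, we get $\|\nabla(p-p_0)\|\le\|\gamma_0\|\le C/R'$. Both $p$ and $p_0$ are uniformly Lipschitz on $B(x,3/2)$, so $p-p_0\to0$ uniformly on $B(x,1)$ as $r\to0$. Put $\gamma=\gamma_0+d^c(p-p_0)$, subtract $p(x)$, and scale back. ∎

## 5. Plurisubharmonic functions on the twistor space

In this section all points lie over $|\zeta|\le1/2$ and all radii are small. For $z=(x,\zeta_0)$, let
$$\Omega_z=\omega_{\zeta_0}+\tfrac i2d\zeta\wedge d\bar\zeta.$$
This form is closed, and $|\Omega-\Omega_z|\le Cr$ on $B(z,r)$. The operator $d^c$ always refers to $\mathcal I$.

**Definition.** Let $0\le c\le1$. An *$(r,c,\varepsilon)$-model at $z$* is a function $\varphi$ on $B(z,r)$ such that, for some smooth real 1-form $\gamma$ on $B(z,r)^\circ$,
$$\Delta\varphi=cm,\qquad dd^c\varphi=c\,\Omega_z+d\gamma,\qquad\|\gamma\|_{z,r}\le\varepsilon r.$$

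Proposition 4.3 has two immediate consequences.

**(Peaks.)** After enlarging $e(r)$, for every $z$ and $r$ there are $t\in[\theta r,r]$ and a $(t,1,e(r))$-model $P$ at $z$ with
$$P(z)=0,\qquad|\nabla P|\le Ct,\qquad|P-\operatorname{dist}(z,\cdot)^2/4|\le t^2/100.$$
Indeed, take $P=p+|\zeta-\zeta_0|^2/4$. Replacing $I_{\zeta_0}\oplus i$ by $\mathcal I$ changes $d^cP$ by $O(t^2)$.

**(Restriction.)** Suppose $B(z',r')\subset B(z,r)$ and $r'\ge\vartheta r$. Then an $(r,c,\varepsilon)$-model at $z$ restricts to an $(r',c,C_\vartheta(\varepsilon+r))$-model at $z'$. Indeed, $\Omega_z-\Omega_{z'}$ is a combination of the $\omega_a$ with coefficients $O(r)$. By Proposition 4.3, applied with radius $r'/\theta$, each $\omega_a$ has a primitive of norm $O(r')$ on $B(z',r')$.

Put $\theta_1=\theta/16$. The next lemma reduces the error of a model by any prescribed factor, on a ball whose relative size is independent of that factor.

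**Lemma 5.1.** *For each $\delta>0$ there are $C_\delta$ and $\delta'>0$ with the following property. Let $\varphi$ be an $(r,c,\varepsilon)$-model at $z$, with $\varepsilon\le1$ and $r\le\delta'\varepsilon$. Then there is a $(\theta_1r,c,\delta\varepsilon)$-model $\varphi'$ at $z$ with*
$$|\varphi-\varphi'|+r|\nabla(\varphi-\varphi')|\le C_\delta\,\varepsilon r^2.$$

*Proof.* Suppose not. Then there are models $\varphi_i$ with $r_i/\varepsilon_i\to0$ for which the conclusion fails with $C_\delta=i$. Rescale the balls to radius 1 and divide $\gamma_i$ by $\varepsilon_ir_i^2$, so that $\|\gamma_i\|_{z_i,1}\le1$.

The form $dd^c\varphi_i$ has type $(1,1)$ and the same trace as $c_i\Omega$. Therefore
$$|(d\gamma_i)^{0,2}|+|\operatorname{tr}d\gamma_i|\le Cr_i/\varepsilon_i\to0.$$
Subtracting from $\gamma_i$ its orthogonal projection to $dW^{1,2}_0$, we may assume $d^*\gamma_i=0$. By (2.4), the forms $\beta_i=\gamma_i^{0,1}$ then satisfy $D\beta_i\to0$ uniformly.

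By Lemma 3.1, the $\beta_i$ are bounded in $W^{1,2}$ on $B(z_i,3/4)$, and hence in $L^p$ for some $p>2$. Pass to a limit space $Y\times\mathbb C$, with base point $z_\infty$. The limit complex structure is Kähler. A subsequence of the $\beta_i$ converges in $L^2$ on compact subsets of the regular part to a $\bar\partial$-closed form $\beta$. By the $L^p$ bound and volume convergence, no $L^2$ mass is lost near the singular set.

The peaks at $z_i$ for the radius $r_i/2$ converge, after rescaling, to a function $P$ on $B(z_\infty,t)$ with $t\in[\theta/2,1/2]$. Since $e(r_i)\to0$, we have $dd^cP=\Omega$ exactly. The set $\{P<t^2/8\}$ is relatively compact in this ball and contains $\overline{B(z_\infty,t/2)}$. By Lemma 3.2 we can write $\beta=\bar\partial F$ on $B(z_\infty,t/2)$.

By Lemma 3.1, on $B(z_\infty,t/3)$ the function $F$ is a $W^{1,2}$-limit of test functions. Fix $\delta''>0$, and transplant a sufficiently good approximation. For large $i$ this gives functions $\tilde F_i$, bounded in $W^{1,2}$, with
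$$\|\beta_i-\bar\partial\tilde F_i\|_{L^2(B(z_i,\theta/8))}\le\delta''.$$
Let $F_i$ be the harmonic replacement of $\tilde F_i$ on this ball, and put $h_i=\tilde F_i-F_i\in W^{1,2}_0$. By (2.4),
$$\|\bar\partial h_i\|^2=\langle\bar\partial\tilde F_i,\bar\partial h_i\rangle\le\delta''\|\bar\partial h_i\|+\|\bar\partial^*\beta_i\|\,\|h_i\|.$$
With the Poincaré inequality, this gives $\|\beta_i-\bar\partial F_i\|\le3\delta''$ for large $i$.

Now $2\operatorname{Re}\bar\partial F_i=d\operatorname{Re}F_i+d^c\operatorname{Im}F_i$. So if $\delta''$ is small, $\varphi_i-\varepsilon_ir_i^2\operatorname{Im}F_i$ is a $(\theta_1r_i,c_i,\delta\varepsilon_i)$-model. The gradient estimate bounds $|F_i|+|\nabla F_i|$ on $B(z_i,\theta_1)$ independently of $i$. This is a contradiction. ∎

**Proposition 5.2.** *Let $z_*\in X\times\{0\}$. There are arbitrarily small $T>0$ and Lipschitz functions $\rho$ on $B(z_*,0.9\,T)$, smooth on the regular part, with*
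$$dd^c\rho\ge\Omega/2,\qquad|\rho-\operatorname{dist}(z_*,\cdot)^2/4|\le T^2/40.$$

The set $\{\rho<T^2/8\}$ then contains $\overline{B(z_*,T/2)}$ and lies in $B(z_*,0.8\,T)$. So Lemma 3.2 applies to it.

*Proof.* **Constants.** Put $\vartheta=\theta\theta_1/2$. Choose $\delta$ small in terms of $\vartheta$, and take $C_\delta$ and $\delta'$ from Lemma 5.1. Put $b=5(2C_\delta+3)/\vartheta^2$, and choose $\varepsilon_0$ small in terms of $b$. Finally, take a peak $\rho_0$ at $z_*$ whose radius $T$ is small in terms of all these constants. Set
$$r_j=\vartheta^jT/100,\qquad\varepsilon_j=2^{-j}\varepsilon_0,\qquad c_j=1-b\sum_{i<j}\varepsilon_i\ge\tfrac34,\qquad B_j=B\Big(z_*,\,T-\sum_{i<j}r_i\Big).$$

We construct functions $\rho_j$ on $B_j$ and constants $K_j$ with the following property.

> $(H_j)$ For each $z\in B_{j+1}$ there is an $(r_j,c_j,\varepsilon_j)$-model $\varphi_z$ at $z$ with $|\nabla\varphi_z|\le K_j$, such that $\varphi_z\le\rho_j$ on $B(z,r_j)$ and $\varphi_z(z)\ge\rho_j(z)-\varepsilon_jr_j^2$.

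Restrictions of $\rho_0$ give $(H_0)$.

**Inductive step.** Assume $(H_j)$, and write $r=r_j$ and $\varepsilon=\varepsilon_j$. The ratio $r_j/\varepsilon_j$ decreases with $j$, so Lemma 5.1 applies to $\varphi_z$ and gives $\varphi'_z$. Let $P_z$ be a peak at $z$ with radius $t_z\in[2\vartheta r,\theta_1r]$. For $y\in B_{j+1}$, define
$$\psi_z=\varphi'_z-b\varepsilon P_z,\qquad\rho_{j+1}(y)=\sup\{\psi_z(y):z\in B_{j+1},\ \operatorname{dist}(y,z)<t_z\}.$$
Taking $z=y$ gives
$$\rho_{j+1}(y)\ge\rho_j(y)-(C_\delta+1)\varepsilon r^2.\tag{5.1}$$
For every $z$ in the supremum we have
$$\psi_z(y)\le\rho_j(y)+C_\delta\varepsilon r^2-b\varepsilon P_z(y).\tag{5.2}$$
So, with a constant $C_1$ depending only on $\delta$, $b$ and the constants of Proposition 4.3,
$$|\rho_{j+1}-\rho_j|\le C_1\varepsilon r^2,\qquad|\nabla\psi_z|\le K_{j+1}:=K_j+C_1\varepsilon r.\tag{5.3}$$

Suppose $\operatorname{dist}(y,z)\ge t_z/2$. Then $P_z(y)\ge t_z^2/20\ge\vartheta^2r^2/5$. By (5.1), (5.2) and the choice of $b$, this forces $\psi_z(y)\le\rho_{j+1}(y)-2\varepsilon r^2$.

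Now let $y\in B_{j+2}$, and choose $z$ with $\psi_z(y)\ge\rho_{j+1}(y)-\varepsilon_{j+1}r_{j+1}^2$. By the previous paragraph, $\operatorname{dist}(y,z)<t_z/2$. So $B(y,r_{j+1})\subset B(z,t_z)$, and $\psi_z\le\rho_{j+1}$ on $B(y,r_{j+1})$. The restriction of $\psi_z$ to this ball is an $(r_{j+1},c_{j+1},\varepsilon')$-model with
$$\varepsilon'\le C_\vartheta\big(\delta\varepsilon+b\,e(r)\,\varepsilon+r\big).$$
The constant $C_\vartheta$ does not depend on $\delta$. So our choices of $\delta$ and then $T$ make $\varepsilon'\le\varepsilon/2$. This proves $(H_{j+1})$.

**The limit.** By (5.3), the $\rho_j$ converge on $B(z_*,0.98\,T)$ to a function $\rho$ with $|\rho-\rho_j|\le2C_1\varepsilon_jr_j^2$, and the $K_j$ are bounded by some $K$. In particular $|\rho-\operatorname{dist}^2/4|\le T^2/50$. If $r_{j+1}\le\operatorname{dist}(y,z)<r_j$, then $(H_j)$ gives
$$\rho(y)\ge\rho(z)-K\operatorname{dist}(y,z)-C\varepsilon_jr_j^2.$$
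So $\rho$ is Lipschitz.

Let $z$ be a regular point, and let $\varphi_j$ be the model at $z$ from $(H_j)$. For large $j$, the ball $B(z,r_j)$ lies in a fixed holomorphic chart. Make the form $\gamma$ of this model coclosed, as in Lemma 5.1. Then $D\gamma^{0,1}$ is given by $\Omega_z^{0,2}$ and $m-\operatorname{tr}\Omega_z$, which are smooth and vanish at $z$. Interior elliptic estimates give
$$|dd^c\varphi_j-c_j\Omega|\le C(\varepsilon_j+r_j)\quad\text{on }B(z,r_j/2).$$
Suppose a smooth function $h$ touches $\rho$ from above at $z$. Then $\varphi_j-h\le C\varepsilon_jr_j^2$ on the ball, and $(\varphi_j-h)(z)\ge-C\varepsilon_jr_j^2$. Average over circles of radius comparable to $r_j$ in the complex lines through $z$, divide by $r_j^2$, and let $j\to\infty$. This gives $dd^ch(z)\ge\frac34\Omega$.

Thus $dd^c\rho\ge\frac34\Omega$ on the regular part in the viscosity sense, and hence as currents. Finally, apply Richberg's regularization on the regular part [De, Ch. I, §5.E]. It uses convolutions in charts and regularized maxima, so it preserves a gradient bound. ∎

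## 6. Proof of Theorem A

Let $\mathcal O_Z$ be the sheaf of continuous functions on $Z$ that are holomorphic on $Z^\circ$. By the remark after Lemma 3.1, its sections are locally Lipschitz, and it contains every holomorphic function on the regular part that is locally $L^2$.

### Step 1. Holomorphic functions separate nearby points

Fix $z_*=(x_*,0)$. By Proposition 4.3, the forms $\omega_a$ have $L^2$ primitives on some ball about $x_*$. Take $T$ in Proposition 5.2 smaller than the radius of this ball.

Fix $\zeta_1$ with $|\zeta_1|\le T/4$. Restricting $\rho$ to the fibre over $\zeta_1$, we can apply Lemma 3.2 on that fibre with $U'=B(x_*,T/3)$.

Let $\alpha$ be an $L^2$ primitive of $\omega_{\zeta_1}$, and solve $\bar\partial F=\alpha^{0,1}$. Then $\phi=\operatorname{Im}F$ satisfies $dd^c\phi=\omega_{\zeta_1}$. By Lemma 3.1 and the gradient estimate, $\phi$ is locally Lipschitz. The bundle with connection $d-it^{-2}\alpha$ has the nowhere vanishing holomorphic section $e^{iF/t^2}$, whose norm is $e^{-\phi/t^2}$.

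Let $x\ne y$ lie in $B(x_*,T/4)$, labelled so that $\phi(y)\le\phi(x)$. Take the section $s_0$ of Lemma 4.1 at $x$, with $\varepsilon$ small and then $t$ very small. Lemma 3.2, with $k=t^{-2}$, gives a holomorphic section $s$ with $\|s-s_0\|_{L^2(U')}\le C\varepsilon$ in the metric $t^{-2}g$. By Lemma 4.2, $|s(x)|>1/2>|s(y)|$. So the holomorphic function $f=se^{-iF/t^2}$ satisfies $|f(x)|>|f(y)|$.

We now extend $f$ off the fibre. Regard it as a function $\tilde f$ independent of $\zeta$. The bundles $T^{0,1}_\zeta$ vary holomorphically and $f$ is locally Lipschitz. So $\bar\partial\tilde f=(\zeta-\zeta_1)\beta$, where $\beta$ is smooth, locally bounded and $\bar\partial$-closed. Solve $\bar\partial u=\beta$ on a smaller neighbourhood of $z_*$, given by Proposition 5.2 and independent of $\zeta_1$ and $f$. Then $\tilde f-(\zeta-\zeta_1)u$ is a holomorphic extension of $f$.

Since $\zeta$ separates the fibres, $\mathcal O_Z(U)$ separates the points of some ball $U$ about $z_*$.

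### Step 2. $Z$ is a normal complex space

The manifold $U^\circ$ is connected, by (2.2) and the Poincaré inequality. Because $\mathcal O_Z(U)$ separates points, we can choose finitely many of its elements, forming a map $H$, such that:

* $H(z_*)=0$;
* $H$ has no zero on the boundary of a smaller ball $B$ about $z_*$;
* $H$ is generically an immersion on $U^\circ$.

For a small Euclidean ball $\mathbb B$ about $0$, the map $H:W=B\cap H^{-1}(\mathbb B)\to\mathbb B$ is proper. Since $H$ is Lipschitz, the closed set $\Sigma=H(W\setminus Z^\circ)$ has Hausdorff dimension at most $2m-4$. Its preimage in $W$ has measure zero.

Over $\mathbb B\setminus\Sigma$, the map $H$ is a proper holomorphic map from a manifold. Its fibres are finite, since holomorphic functions separate their points. By Remmert's theorem, the image is analytic of pure dimension $m$ in $\mathbb B\setminus\Sigma$. Shiffman's theorem [Sh] says that such a set has analytic closure when $\mathcal H^{2m-1}(\Sigma)=0$. Hence $A=H(W)$ is analytic.

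Only finitely many components of $A$ meet a slightly smaller ball. Append to $H$ functions separating a general fibre over each of these components, and restrict to that ball. The preceding discussion still applies, and now $H$ is generically injective. So $H$ is biholomorphic over $A_{\rm reg}\setminus\Sigma$.

The set $\Sigma$ is removable for holomorphic functions on $A_{\rm reg}$. So every element of $\mathcal O_Z(W)$ descends to a locally bounded holomorphic function on $A_{\rm reg}$, that is, to a holomorphic function on the normalization $\tilde A$. Conversely, holomorphic functions on $\tilde A$ pull back to sections of $\mathcal O_Z$, by Riemann's extension theorem on $Z^\circ$.

Therefore $H$ lifts to a continuous proper surjection $W\to\tilde A$ through which every element of $\mathcal O_Z(U)$ factors. By Step 1 the lift is injective, so it is a homeomorphism. The same argument on open subsets identifies the two structure sheaves.

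### Step 3. Local triviality

The form $\sigma'_\zeta=\partial_\zeta\sigma_\zeta$ has no $(0,2)$-part for $I_\zeta$, because it is the derivative of a family of $(2,0)$-forms. Near a given point, choose $L^2$ primitives $a_\zeta$ of $\sigma'_\zeta$ that depend affinely on $\zeta$. View them as a 1-form $a$ on $Z^\circ$. Then $da=\sigma'_\zeta+d\zeta\wedge\partial_\zeta a_\zeta$ has no $(0,2)$-part.

By Proposition 5.2 and Lemma 3.2, we can solve $\bar\partial u=a^{0,1}$ near the point. The form
$$\Theta=\sigma_\zeta+d\zeta\wedge(a-du)$$
is closed and of type $(2,0)$, hence holomorphic. It is nondegenerate on the fibres. So its kernel is spanned by a holomorphic vector field $\Xi$ with $\Xi(\zeta)=1$.

In a local embedding, $Z\setminus Z^\circ$ has Hausdorff codimension at least 4. So $\Xi$ extends to $Z_{\rm reg}$, and by normality to a derivation of $\mathcal O_Z$. Its flow identifies $Z$ locally with the product of a fibre and a disc.

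The fibres $X_\lambda$ are therefore normal. Their holomorphic functions are the continuous functions that are $I_\lambda$-holomorphic on $M$. In particular, the fibre for the original complex structure is $X$. This proves (1).

### Step 4. The fibres

By local triviality, properness and the connectedness of $\mathbb P^1$, every germ of $X_\lambda$ is isomorphic to a germ of $X$. So $X_\lambda$ has rational singularities.

The set $X\setminus M$ has Hausdorff codimension at least 4 in local embeddings of $X_\lambda$. Hence $\sigma_\lambda$ extends to $(X_\lambda)_{\rm reg}$, and it stays nondegenerate because $X\setminus M$ contains no divisor. By [KS], $X_\lambda$ is a symplectic variety.

By Step 1, $\omega_\lambda$ has continuous local potentials $\phi$. A local embedding $H$ is Lipschitz, so $\phi-\varepsilon|H|^2$ is plurisubharmonic on $M$ for small $\varepsilon$. It is then plurisubharmonic on the regular locus, since closed sets of codimension greater than 2 are removable, and on $X_\lambda$ by normality. Differences of these potentials are locally real parts of holomorphic functions, as one sees on a resolution. By Varouchas's theorem [Va], such continuous strictly plurisubharmonic potentials can be smoothed without changing their differences. So $X_\lambda$ is Kähler and $[\omega_\lambda]$ is a Kähler class.

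Near a point of $(X_\lambda)_{\rm reg}$, the form $\omega_\lambda$ dominates a smooth metric, and $\omega_\lambda^N$ is a constant multiple of $\sigma_\lambda^n\wedge\bar\sigma_\lambda^n$. So $\omega_\lambda$ has bounded coefficients there, and the Monge–Ampère equation holds across $X\setminus M$. By the uniqueness in (I1), $\omega_\lambda$ is the Ricci-flat metric of its class. This proves (3).

In particular, $g$ is smooth on $(X_\lambda)_{\rm reg}$. All points of this set are therefore metrically regular, and $(X_\lambda)_{\rm reg}=M$ by (I3).

Finally, by (I2), the holomorphic $p$-forms on $(M,I_\lambda)$ are exactly the parallel $(p,0)$-forms. Multiplication by unit quaternions identifies these spaces for different $\lambda$. Since $h^1(\mathcal O)$ equals the number of holomorphic 1-forms, $X_\lambda$ is primitive if $X$ is. This proves (2). ∎

## 7. Proof of Theorem B

We use the following results, none of which restricts $b_2$.

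* [BL2, §§4–6] The space $\mathfrak M_\Lambda$ is a possibly non-Hausdorff complex manifold, and $\mathcal P$ is a local isomorphism. Inseparable points have bimeromorphic underlying varieties.
* [DHP, Lemma 2.3 and Theorem 2.36] On a normal compact Kähler variety, the nef cone is the closure of the Kähler cone. A $(1,1)$-class is nef if and only if it is pseudoeffective on every irreducible subvariety.
* [DP] On a compact Kähler manifold, a nef class with positive top self-intersection is big.

View a point of $\mathcal D$ as an oriented positive plane in $\Lambda_{\mathbb R}$. Let $\mathcal G\subset\mathcal D$ be the set of planes $y$ with the following property: every rational tensor invariant under the rotations of $y$ is invariant under the rotations of all positive planes. The latter rotations generate $\mathrm{SO}(\Lambda_{\mathbb R})^0$.

The complement of $\mathcal G$ is a countable union of proper Hodge loci, which are closed analytic subsets. So $\mathcal G$ meets every connected open set in a dense connected set.

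**Lemma 7.1.** *Let $(X,\mu)\in\mathfrak M$ have period in $\mathcal G$.*

1. *The Kähler cone of $X$ is a connected component of $\{\alpha\in H^{1,1}(X,\mathbb R):q(\alpha)>0\}$.*
2. *No other point of $\mathfrak M$ is inseparable from $(X,\mu)$.*

*Proof.* Let $V\subset X$ be a subvariety of dimension $p>0$. The rational polynomial $\alpha\mapsto\int_V\alpha^p$ is invariant under rotation of the period plane, and hence under $\mathrm{SO}(\Lambda_{\mathbb R})^0$. It is positive on Kähler classes. So $p$ is even, and the polynomial is a positive multiple of $q^{p/2}$. In particular $X$ contains no curves.

(1) Let $\mathcal C$ be the component containing the Kähler cone. We show by induction on $\dim V$ that every $\alpha\in\mathcal C$ is nef on a Kähler resolution $\tilde V$ of $V$.

The set of $\alpha\in\mathcal C$ that are nef on $\tilde V$ is nonempty and closed. Each such class is big on $\tilde V$, so nearby classes are big too. By induction, these nearby classes are pseudoeffective on all proper subvarieties of $\tilde V$. So they are nef, and the set is also open. It is therefore all of $\mathcal C$.

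It follows that the open cone $\mathcal C$ consists of nef classes on $X$, and hence of Kähler classes.

(2) Let $(X',\mu')$ be inseparable from $(X,\mu)$. It has the same period, and there is a bimeromorphic map $X\dashrightarrow X'$. Resolve this map by a projective modification of $X$. Since $X'$ contains no curves, the fibres of the modification are contracted. So the map is holomorphic, and by symmetry it is an isomorphism.

Through the markings, it induces a Hodge automorphism of $\Lambda$. This automorphism commutes with $\mathrm{SO}(\Lambda_{\mathbb R})^0$, so it is $\pm1$.

For a Kähler class $\kappa$, the triple $(\operatorname{Re}\sigma,\operatorname{Im}\sigma,\kappa)$ orients the positive 3-spaces of $\Lambda_{\mathbb R}$. This orientation is constant on $\mathfrak M$, because Kähler classes extend continuously to nearby fibres [Bin]. Since $-1$ reverses it, the sign is $+1$, and the two marked varieties are isomorphic. ∎

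A *twistor line* is a conic $\mathcal D\cap\mathbb P(W_{\mathbb C})$, where $W\subset\Lambda_{\mathbb R}$ is a positive 3-space.

**Lemma 7.2.** *Let $w\in\mathfrak M$ have period $y\in\mathcal G$. Then every twistor line through $y$ lifts continuously to $\mathfrak M$ through $w$.*

*Proof.* By Lemma 7.1(1), the line $W\cap y^\perp$ contains a Kähler class. Apply Theorem A to this class, and mark the fibres using the homeomorphism $Z=X\times\mathbb P^1$. Since $H^2(X)\to H^2(M)$ is injective, the period of the fibre over $\zeta$ is $[\sigma]+2\zeta[\omega_1]-\zeta^2[\bar\sigma]$. These periods parametrize the conic. ∎

The rest adapts Verbitsky's argument, as presented in [Hu2].

A *generic section* over an open set $B\subset\mathcal D$ is a map $s:B\cap\mathcal G\to\mathfrak M$ that agrees, near every point of $B$, with a continuous local section of $\mathcal P$. Suppose $B$ is connected and two generic sections agree at one point. Their agreement set is open because $\mathcal P$ is a local homeomorphism, and closed by Lemma 7.1(2). So they are equal.

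**Claim.** A generic section $s$ over a ball $B$ that is relatively compact in a chart extends to a larger concentric ball.

Let $y=[\sigma]\in\partial B$. Near $y$, write periods as
$$\sigma+v-\frac{q(v)}{2q(\sigma,\bar\sigma)}\,\bar\sigma,\qquad v\in y^\perp\otimes\mathbb C.$$
In this chart the twistor lines through $y$ are the lines $\mathbb Cv$ with $v$ real and $q(v)>0$. An open subset of the real space $y^\perp$ is not covered by countably many proper complex analytic subsets. So some twistor line $\Gamma$ through $y$ meets $\mathcal G$ and is transverse to $\partial B$ at $y$. The set $\Gamma\setminus\mathcal G$ is then countable.

Choose a small disc $\Gamma_0\subset\Gamma$ about $y$ such that $\Gamma_0\cap B$ is connected. By Lemma 7.2, $\Gamma$ has a lift $\tau$ that agrees with $s$ at one point of $\Gamma_0\cap B\cap\mathcal G$. This set is connected, so $\tau=s$ on all of it.

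Let $s_y$ be the local section of $\mathcal P$ through $\tau(y)$, defined on a small ball $B_y$ centred at $y$. It agrees with $\tau$ near $y$. So it agrees with $s$ at some point of $B\cap B_y\cap\mathcal G$, and hence on that whole set. If two of the balls $B_y$ meet, their intersection meets $B$. So the sections $s_y$ glue as generic sections. Compactness of $\partial B$ now proves the claim.

By the claim, a germ of a generic section at the centre of a coordinate ball extends uniquely to the whole ball. Any point of the ball can be made its centre by an automorphism. Hence the sheaf of generic sections is locally constant. Since $\mathcal D$ is homotopy equivalent to $S^2$, this sheaf is constant.

The local section through a point $w\in\mathfrak M$ therefore extends to a generic section over all of $\mathcal D$. This extension is locally constant as a function of $w$. Since $\mathfrak M$ is connected, it is a single generic section $s$.

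Because $s$ agrees with a local section of $\mathcal P$ near every point of $\mathcal D$, the map $\mathcal P:\mathfrak M\to\mathcal D$ is surjective. If $\mathcal P(w)=\mathcal P(w')$, then the local sections through $w$ and $w'$ both agree with $s$ on the dense set $\mathcal G$. So $w$ and $w'$ are inseparable, and the underlying varieties are bimeromorphic. If the common period lies in $\mathcal G$, then $w=w'$. Conversely, inseparable points have the same period because $\mathcal D$ is Hausdorff. ∎
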